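# Simplices in the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which finite patterns can be avoided by sets of full Hausdorff dimension, and we prove Bourgain's density theorem for simplices with $d+1$ vertices in $\mathbb R^d$, $d\ge3$.

More exactly, let $d\ge 3$ and let $a\subset\mathbb R^d$ consist of $d+1$ affinely independent points. There is $\varepsilon>0$ such that every Borel set $K\subset\mathbb R^d$ with $\dim_{\mathrm H}K>d-\varepsilon$ contains a similar copy of $a$. Every set of positive upper Banach density contains congruent copies of all large dilates of $a$. In particular, both statements hold for the regular tetrahedron in $\mathbb R^3$.

## 1. Introduction

### 1.1. Simplices in large sets

The results are stated in the following terms.

**Notation 1.1.** A *simplex* in $\mathbb R^d$ is a tuple $a=(a_0,\dots,a_d)$ of $d+1$ affinely independent points. For $\theta\in(0,1]$, let $\mathcal S_\theta$ be the family of simplices with
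$$\max_{i,j}|a_i-a_j|\le1\qquad\text{and}\qquad|\det(a_1-a_0,\dots,a_d-a_0)|\ge\theta .$$
This family is invariant under translations and under relabelling the vertices. Every simplex has a dilate in some $\mathcal S_\theta$.

**Definition 1.2.** A set $K\subset\mathbb R^d$ *contains a congruent copy* of $a$ if there are $x\in\mathbb R^d$ and $g\in SO(d)$ with $x+ga_i\in K$ for all $i$. A finite set $F\subset \mathbb R^d$ is *avoidable* if some compact $K\subset\mathbb R^d$ with $\dim_{\mathrm H}K=d$ has no subset similar to $F$.

Falconer [Fa], Keleti [Ke] and Maga [Ma] showed that all three-point sets in $\mathbb R$ and $\mathbb R^2$ are avoidable. The situation in higher dimensions was raised as a problem in [H+]. Máthé [Má, §6] singled out the equilateral triangle and the regular tetrahedron in $\mathbb R^3$ as cases where the largest dimension of an avoiding set was unknown.

Iosevich and Liu [IL] obtained the first positive result, for equilateral triangles in $\mathbb R^d$, $d\ge4$. Iosevich and Magyar [IM] then proved that affinely independent sets of at most $d$ points in $\mathbb R^d$ are not avoidable. This covers the triangle in $\mathbb R^3$, but not the tetrahedron.

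The same restriction on the number of vertices occurs in Bourgain's theorem [Bo]: a set of positive upper density in $\mathbb R^d$ contains congruent copies of all large dilates of any affinely independent set of at most $d$ points. It persists in the extension to distance graphs by Lyall and Magyar [LM]. With more vertices, Furstenberg, Katznelson and Weiss [FKW] and Ziegler [Zi] find copies in every neighbourhood of the set, rather than in the set itself.

To our knowledge, the case of $d+1$ vertices has remained open in both problems for every $d\geq 3$. We settle it.

**Theorem A.** *Let $d\ge3$ and $\theta\in(0,1]$. There exists $\varepsilon=\varepsilon(d,\theta)>0$ with the following property. If $K\subset\mathbb R^d$ is Borel and $\dim_{\mathrm H}K>d-\varepsilon$, then there is $r>0$ such that $K$ contains a congruent copy of $ra$ for every $a\in\mathcal S_\theta$.*

Together with the known constructions, this gives a complete classification.

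**Corollary 1.3.** *Let $d\ge1$. A non-empty finite set $F\subset\mathbb R^d$ is avoidable if and only if it is affinely dependent, or $d=2$ and $F$ has three points.*

**Theorem B.** *Let $d\ge3$ and $\theta\in(0,1]$. Let $E\subset\mathbb R^d$ be measurable with*
$$\bar d(E):=\limsup_{L\to\infty}\ \sup_{x\in\mathbb R^d}L^{-d}\,|E\cap(x+[0,L]^d)|>0 .$$
*Then there is $\lambda_0$ such that $E$ contains a congruent copy of $\lambda a$ for all $\lambda\ge\lambda_0$ and all $a\in\mathcal S_\theta$.*

**Remark 1.4.** In Theorem A a single $r$ serves all shapes. Hence, if $\dim_{\mathrm H}K$ is close enough to $d$, the set of distance vectors $(|x_i-x_j|)_{0\le i<j\le d}$ with $x_i\in K$ has non-empty interior. Palsson and Romero Acosta [PR] proved results of this type for at most $d$ vertices.

The dependence of $\varepsilon$ on $\theta$ cannot be removed; see Proposition 5.2. Two problems are not resolved here.

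**Question 1.5.** Does Theorem B hold for $d=2$?

**Question 1.6.** What is the best $\varepsilon$ for the regular tetrahedron? A plane shows that it is at most $1$, and our proof gives only a very small value.

### 1.2. Lower bounds on the number of simplices

Theorems A and B come from lower bounds for the following quantity.

**Definition 1.7** (Counting form). For a simplex $a$ and real functions $f_i\in L^2\cap L^\infty(\mathbb R^d)$, let
$$\Lambda_a(f_0,\dots,f_d):=\int_{SO(d)}\int_{\mathbb R^d}\prod_{i=0}^df_i(x+ga_i)\,dx\,dg,\qquad\Lambda_a(f):=\Lambda_a(f,\dots,f).$$
Fix a non-negative $\varphi\in C_c^\infty(B(0,1))$ with integral $1$, and put $\varphi_\delta:=\delta^{-d}\varphi(\cdot/\delta)$.

Our strategy resembles the one by which Orponen and Rutar [OR] solved the visibility problem in the plane. Their Theorem B sharpens an incidence lower bound of Cohen, Pohoata and Zakharov [CPZ]. If the Frostman constant $C$ is independent of $\delta$, they obtain at least $\sim C^{-\kappa}$ times the expected number of $\delta$-incidences, between points at distance $\gtrsim C^{-\kappa}$.

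Their proof finds separated incidences at one intermediate scale $\Delta$, independent of $\delta$. It then sums a high-low inequality over the scales below $\Delta$. Because of the separation, the configurations do not collapse as $\delta\to0$. Here is the counterpart for simplices.

**Theorem C.** *Let $d\ge3$ and $\theta\in(0,1]$. There exist $\varepsilon>0$ and $\kappa\ge1$, depending only on $d$ and $\theta$, such that the following holds for all $C\ge1$.*

*Let $\mu$ be a Borel probability measure on $[0,1)^d$ with $\mu(Q)\le C\ell(Q)^{d-\varepsilon}$ for all dyadic cubes $Q\subset[0,1)^d$. Then there is $r\in[\kappa^{-1}C^{-\kappa},1]$ such that*
$$\Lambda_{ra}(\mu*\varphi_\delta)\ge\kappa^{-1}C^{-\kappa},\qquad a\in\mathcal S_\theta,\quad\delta\in2^{-\mathbb N}\cap(0,\kappa^{-1}C^{-\kappa}].$$

The proof of Theorem C must address two issues.

1. At the intermediate scale we use Bourgain's pigeonholing of scales [Bo]. It requires a bounded density, which is one reason why $\varepsilon$ must be small. Related rescaling and frequency-gap arguments appear in [IM] and in the work of Kuca, Orponen and Sahlsten [KOS].
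2. A high-low inequality for $\Lambda_a$ is needed. The proofs in [Bo] and [IM] fix all vertices but one, and use Fourier decay of the sphere on which the last vertex moves. With $d+1$ vertices, that sphere degenerates to two points.

The main new ingredient deals with the second issue.

**Theorem D** (High-low inequality). *Let $d\ge3$ and $\theta\in(0,1]$. There exists $\sigma=\sigma(d,\theta)\in(0,1]$ such that for all $a\in\mathcal S_\theta$, all $0<\delta\le r$, and all real $f\in L^2\cap L^\infty(\mathbb R^d)$,*
$$|\Lambda_{ra}(f)-\Lambda_{ra}(f*\varphi_\delta)|\lesssim(\delta/r)^\sigma\,\|f\|_2^2\,\|f\|_\infty^{d-1}.$$

The idea is to split the vertices into an edge and the opposite face. The product of the functions on the edge is unchanged by rotations about the edge, and the same holds for the face. For $d\ge3$ these two groups of rotations generate all rigid motions. Averaging over one and then the other is therefore a smoothing operation.

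The principle that generation implies smoothing is due to Christ [Ch] and Ricci and Stein [RS]; see also [CNSW]. We prove the version we need, since its constants must be uniform in $a$.

### 1.3. Outline of the paper

Theorem D yields an initial estimate, Lemma 3.1, and the two together give the remaining results:
$$\text{Theorem D}\ \Longrightarrow\ \text{Lemma 3.1}\ \Longrightarrow\ \text{Theorem B},$$
$$\text{Theorem D and Lemma 3.1}\ \Longrightarrow\ \text{Theorem C}\ \Longrightarrow\ \text{Theorem A}.$$
Section 2 deduces Theorems A and B. Section 3 proves Lemma 3.1 and Theorem C, assuming Theorem D. Section 4 proves Theorem D, apart from a smoothing lemma whose proof is in Appendix A. Section 5 contains the constructions and the proof of Corollary 1.3.

### Notation

Outside Section 5 we assume $d\ge3$. Constants implicit in $\lesssim$ may depend on $d$, $\theta$ and the fixed function $\varphi$. The side-length of a cube $Q$ is $\ell(Q)$. Haar measures on compact groups have total mass $1$, and $\mathbb T:=\mathbb R/2\pi\mathbb Z$. We write $\|f\|_{H^{-1}}:=\|(1+|\xi|)^{-1}\hat f\|_2$.

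The form $\Lambda_a$ is unchanged if $a$ is translated, or if the vertices and the functions are permuted together.

## 2. Reduction of the main results to lower bounds for the counting form

### 2.1. Sets of large dimension

*Proof of Theorem A assuming Theorem C.* Let $\varepsilon$ be given by Theorem C, and let $\dim_{\mathrm H}K>d-\varepsilon$. By Frostman's lemma, $K$ contains the compact support of a probability measure $\mu$ with $\mu(B(x,t))\le C't^{d-\varepsilon}$ for all $x$ and $t$. After a homothety we may assume that $\operatorname{spt}\mu\subset[0,1)^d$. Then Theorem C applies with some $C$, and provides a number $r>0$.

Fix $a\in\mathcal S_\theta$. For all small dyadic $\delta$ we have $\Lambda_{ra}(\mu*\varphi_\delta)>0$. Hence there are $x_\delta\in\mathbb R^d$ and $g_\delta\in SO(d)$ with
$$\operatorname{dist}(x_\delta+rg_\delta a_i,\operatorname{spt}\mu)\le\delta,\qquad0\le i\le d.$$
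The pairs $(x_\delta,g_\delta)$ are bounded, so they have a limit point $(x,g)$ as $\delta\to0$. Since $r$ does not depend on $\delta$, we get $x+rga_i\in\operatorname{spt}\mu\subset K$ for all $i$. ∎

### 2.2. Sets of positive density

*Proof of Theorem B assuming Lemma 3.1.* Call $\lambda$ *bad* if there is $a\in\mathcal S_\theta$ such that $E$ contains no congruent copy of $\lambda a$. Suppose that there are arbitrarily large bad numbers.

Let $\eta$ and $J$ be given by Lemma 3.1 with $\rho:=\bar d(E)/2$. Choose bad numbers $\lambda_1>\dots>\lambda_J$ with $\lambda_{j+1}\le\eta^2\lambda_j$. Then choose a cube $x_0+[0,L]^d$ with $L\ge\lambda_1/\eta$ in which $E$ has density at least $\rho$.

Apply Lemma 3.1 to the indicator function $f$ of $L^{-1}(E-x_0)\cap[0,1]^d$ and to $r_j:=\lambda_j/L$. For some $j$ we have $\Lambda_{r_ja}(f)>0$ for all $a\in\mathcal S_\theta$. Thus $\lambda_j$ is not bad, a contradiction. ∎

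## 3. A lower bound with polynomial constant dependence

In this section we assume Theorem D.

### 3.1. The initial estimate

The next lemma is Bourgain's argument from [Bo], with Theorem D controlling the high frequencies. Put $c_1:=\frac12\,5^{-d^2}$.

**Lemma 3.1.** *For every $\rho\in(0,1]$ there exist $\eta\in(0,\frac12]$ and $J\ge 1$, depending only on $d,\theta,\rho$, with the following property.*

*Let $f\colon\mathbb R^d\to[0,1]$ be measurable and supported in $[-1,2]^d$, with $\int f\ge\rho$. Let $r_1,\dots,r_J>0$ satisfy $r_1\le\eta$ and $r_{j+1}\le\eta^2r_j$. Then there is $j$ such that*
$$\Lambda_{r_ja}(f)\ge c_1\rho^{d+1},\qquad a\in\mathcal S_\theta.$$

*Proof.* The intervals $(\eta r_j,r_j/\eta)$ are disjoint. Therefore, for every $\xi\in\mathbb R^d$,
$$\sum_{j=1}^J|\hat\varphi(\eta r_j\xi)-\hat\varphi(r_j\xi/\eta)|\le\int_0^\infty|\xi\cdot\nabla\hat\varphi(t\xi)|\,dt\lesssim1.$$
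By Plancherel's theorem, there is $r\in\{r_1,\dots,r_J\}$ such that the functions $u:=f*\varphi_{\eta r}$ and $v:=f*\varphi_{r/\eta}$ satisfy
$$\|u-v\|_2\lesssim J^{-1/2}.$$
This choice of $r$ does not involve $a$.

Fix $a\in\mathcal S_\theta$, translated so that $a_0=0$. Theorem D gives
$$|\Lambda_{ra}(f)-\Lambda_{ra}(u)|\lesssim\eta^\sigma.\tag{3.1}$$
The functions $u,v$ take values in $[0,1]$ and have $L^2$ norm $\lesssim1$. Replacing $u$ by $v$ one vertex at a time and using Cauchy–Schwarz, we get
$$|\Lambda_{ra}(u)-\Lambda_{ra}(v)|\lesssim J^{-1/2}.\tag{3.2}$$
Next, $\|\nabla v\|_\infty\lesssim\eta/r$, so $|v(x+rga_i)-v(x)|\lesssim\eta$ for all $x,g,i$. Since $\int v\lesssim1$, it follows that
$$\Big|\Lambda_{ra}(v)-\int v^{d+1}\Big|\lesssim\eta.\tag{3.3}$$

Finally, $r/\eta\le1$, so $v$ is supported in $[-2,3]^d$. Hölder's inequality gives
$$\int v^{d+1}\ge5^{-d^2}\Big(\int v\Big)^{d+1}\ge2c_1\rho^{d+1}.$$
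If $\eta$ is small enough and $J$ is large enough, the errors (3.1)–(3.3) add up to at most $c_1\rho^{d+1}$. ∎

### 3.2. Proof of Theorem C

We first treat measures with Frostman constant $1$.

**Proposition 3.2.** *There exist $\varepsilon\in(0,\frac12)$ and $\Delta\in2^{-\mathbb N}$, depending only on $d$ and $\theta$, such that the following holds.*

*Let $\nu$ be a probability measure on $[0,1)^d$ with $\nu(Q)\le\ell(Q)^{d-2\varepsilon}$ for all dyadic $Q\subset[0,1)^d$. Then there is $r\in[\Delta,1]$ such that*
$$\Lambda_{ra}(\nu*\varphi_\delta)\ge c_1/2,\qquad a\in\mathcal S_\theta,\quad\delta\in2^{-\mathbb N}\cap(0,\Delta].$$

*Proof.* We fix $\varepsilon$ last. For now we only require $2d\varepsilon\le\sigma/2$. Write $\nu_\delta:=\nu*\varphi_\delta$. A ball of radius $\delta\in2^{-\mathbb N}$ meets at most $3^d$ dyadic cubes of side $\delta$, so
$$\|\nu_\delta\|_\infty\le A\delta^{-2\varepsilon},\qquad\|\nu_\delta\|_2^2\le\|\nu_\delta\|_\infty,\tag{3.4}$$
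where $A:=\max\{1,3^d\|\varphi\|_\infty\}$. Let $\eta$ and $J$ be given by Lemma 3.1 with $\rho:=1/(2A)$, and put $r_j:=\eta^{2j-1}$ for $1\le j\le J$.

*The high-low step.* Let $r\in[r_J,1]$, let $\delta\le r_J$ be dyadic, and let $a\in\mathcal S_\theta$. Observe that
$$\nu_\delta*\varphi_{\delta/2}=\nu_{\delta/2}*\varphi_\delta.$$
By Theorem D, the value of $\Lambda_{ra}$ at this function is close to both $\Lambda_{ra}(\nu_\delta)$ and $\Lambda_{ra}(\nu_{\delta/2})$. Using (3.4), we obtain
$$|\Lambda_{ra}(\nu_\delta)-\Lambda_{ra}(\nu_{\delta/2})|\le A'(\delta/r)^\sigma\delta^{-2d\varepsilon}\le A'r_J^{-\sigma}\delta^{\sigma/2},\tag{3.5}$$
where $A'$ depends only on $d$ and $\theta$.

*The intermediate scale.* Choose a dyadic $\Delta\le r_J$ so small that
$$A'r_J^{-\sigma}\sum_{\delta\in2^{-\mathbb N}\cap(0,\Delta]}\delta^{\sigma/2}\le c_1/2.\tag{3.6}$$
This choice is independent of $\varepsilon$. Now fix $\varepsilon>0$ so small that also $\Delta^{-2\varepsilon}\le2$.

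By (3.4), the function $f:=\rho\nu_\Delta$ takes values in $[0,1]$. It is supported in $[-1,2]^d$ and has integral $\rho$. Lemma 3.1 provides $r\in\{r_1,\dots,r_J\}$ with
$$\Lambda_{ra}(\nu_\Delta)=\rho^{-d-1}\Lambda_{ra}(f)\ge c_1,\qquad a\in\mathcal S_\theta.$$
Summing (3.5) over the dyadic scales between $\delta$ and $\Delta$, and using (3.6), completes the proof. ∎

The general case follows by rescaling a cube of maximal density, as in [CPZ].

*Proof of Theorem C.* Take $\varepsilon$ and $\Delta$ from Proposition 3.2. For dyadic $Q\subset[0,1)^d$ let
$$m(Q):=\mu(Q)/\ell(Q)^{d-2\varepsilon}.$$
Then $m([0,1)^d)=1$ and $m(Q)\le C\ell(Q)^\varepsilon$. Hence $m$ attains its maximum at some cube $Q$. Its side-length $\ell$ satisfies
$$\ell\ge C^{-1/\varepsilon}\qquad\text{and}\qquad\mu(Q)\ge\ell^{d-2\varepsilon}\ge\ell^d.$$

Let $S$ be the homothety taking $Q$ to $[0,1)^d$, and let $\nu$ be the image of $\mu|_Q/\mu(Q)$ under $S$. By maximality, $\nu$ satisfies the hypothesis of Proposition 3.2. Let $r'\in[\Delta,1]$ be the number it provides, and put $r:=\ell r'$.

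We have the pointwise bound
$$\mu*\varphi_\delta\ge\mu(Q)\ell^{-d}\,(\nu*\varphi_{\delta/\ell})\circ S\ge(\nu*\varphi_{\delta/\ell})\circ S.$$
Consequently, for all dyadic $\delta\le\ell\Delta$ and all $a\in\mathcal S_\theta$,
$$\Lambda_{ra}(\mu*\varphi_\delta)\ge\ell^d\Lambda_{r'a}(\nu*\varphi_{\delta/\ell})\ge\tfrac12c_1C^{-d/\varepsilon}.$$
The theorem follows with $\kappa:=\max\{d/\varepsilon,\ 1/\Delta,\ 2/c_1\}$. ∎

## 4. The high-low inequality for simplices

### 4.1. Rotations about an edge and about the opposite face

Let $G$ be the group of orientation-preserving isometries of $\mathbb R^d$. We write its elements as $\gamma=(x,g)$, where $\gamma y=x+gy$, and identify $SO(d)$ with the subgroup fixing the origin. The measure $d\gamma=dx\,dg$ is invariant under right translations. Thus
$$R_hV(\gamma):=V(\gamma h),\qquad h\in G,$$
defines unitary operators on $L^2(G)$, and $R_hR_{h'}=R_{hh'}$. The Lie algebra $\mathfrak g$ of $G$ consists of the affine vector fields $y\mapsto By+v$ with $B\in\mathfrak{so}(d)$ and $v\in\mathbb R^d$.

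**Definition 4.1.** Let $a$ be a simplex with $a_0=0$.

- Let $X_0\in\mathfrak g$ generate the unit-speed rotation about the affine span of $a_2,\dots,a_d$, which has codimension $2$.
- Choose an orthonormal basis of $a_1^\perp$. Let $X_1,\dots,X_m\in\mathfrak g$, $m=\binom{d-1}2$, generate the unit-speed rotations about the origin in its coordinate planes.

The maps $t\mapsto\exp(tX_j)$ are $2\pi$-periodic. Define
$$P_j:=\int_{\mathbb T}R_{\exp(tX_j)}\,dt,\qquad T:=P_0P_1\cdots P_m.$$

Each $P_j$ is an orthogonal projection on $L^2(G)$. Near any given simplex, the fields $X_j$ can be chosen to depend continuously on $a$.

The next lemma is the step that fails in the plane.

**Lemma 4.2.** *The fields $X_0,\dots,X_m$ generate $\mathfrak g$ as a Lie algebra.*

*Proof.* Let $\mathfrak h$ be the subalgebra they generate, and let $\mathfrak h'\subset\mathfrak{so}(d)$ consist of the linear parts of its elements.

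We first show that $\mathfrak h'=\mathfrak{so}(d)$. The fields $X_1,\dots,X_m$ span
$$\mathfrak k:=\{B\in\mathfrak{so}(d):Ba_1=0\}.$$
The map $B\mapsto Ba_1$ identifies the $\mathfrak k$-module $\mathfrak{so}(d)/\mathfrak k$ with $a_1^\perp$. This real module is irreducible because $d-1\ge2$. So it suffices to find one element of $\mathfrak h'$ outside $\mathfrak k$.

The linear part of $X_0$ has kernel $\operatorname{span}\{a_3-a_2,\dots,a_d-a_2\}$. By affine independence, this kernel does not contain $a_1=a_1-a_0$. Hence $\mathfrak h'=\mathfrak{so}(d)$.

The constant fields in $\mathfrak h$ form an $\mathfrak{so}(d)$-invariant subspace of $\mathbb R^d$, so this subspace is $\mathbb R^d$ or $\{0\}$. In the first case $\mathfrak h=\mathfrak g$. In the second case,
$$\mathfrak h=\{y\mapsto By+v(B):B\in\mathfrak{so}(d)\},$$
where $v$ is linear and $v([B,B'])=Bv(B')-B'v(B)$. Since $d\ge3$, the algebra $\mathfrak{so}(d)$ is semisimple. By Whitehead's first lemma, every such cocycle has the form $v(B)=-Bp$ for some $p\in\mathbb R^d$. Thus all the fields $X_j$ vanish at $p$.

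The common zeros of $X_1,\dots,X_m$ form the line through $a_0$ and $a_1$. The zeros of $X_0$ form the affine span of $a_2,\dots,a_d$. These two sets are disjoint, by affine independence. So the second case cannot occur. ∎

Let $|k|$ denote the distance from $k\in SO(d)$ to the identity in a fixed bi-invariant Riemannian metric. The following consequence of Lemma 4.2 is proved in Appendix A.

**Lemma 4.3** (Smoothing). *There exists $c=c(d,\theta)\in(0,1]$ such that for every $a\in\mathcal S_\theta$ with $a_0=0$, the fields in Definition 4.1 can be chosen so that*
$$\|T(R_k-I)\|_{L^2(G)\to L^2(G)}\lesssim|k|^c,\qquad k\in SO(d).$$

### 4.2. Completing the proof of Theorem D

**Proposition 4.4.** *There exists $b=b(d)>0$ such that for all $a\in\mathcal S_\theta$, all $\eta\in(0,1]$ and all real $f_i\in L^2\cap L^\infty$,*
$$|\Lambda_a(f_0,\dots,f_d)|\lesssim\big(\eta^c\|f_1\|_2+\eta^{-b}\|f_1\|_{H^{-1}}\big)\,\|f_2\|_2\prod_{i\ne1,2}\|f_i\|_\infty.$$

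*Proof.* Translate so that $a_0=0$, and define
$$V(\gamma):=f_0(\gamma a_0)f_1(\gamma a_1),\qquad U(\gamma):=\prod_{i=2}^df_i(\gamma a_i).$$
Then $\Lambda_a(f_0,\dots,f_d)=\langle U,V\rangle_{L^2(G)}$, and
$$\|V\|_2\le\|f_0\|_\infty\|f_1\|_2,\qquad\|U\|_2\le\|f_2\|_2\prod_{i\ge3}\|f_i\|_\infty.\tag{4.1}$$

For $j\ge1$ the rotations $\exp(tX_j)$ fix $a_0$ and $a_1$, so $P_jV=V$. The rotations $\exp(tX_0)$ fix $a_2,\dots,a_d$, so $P_0U=U$. Therefore
$$\langle U,V\rangle=\langle U,TV\rangle.$$

Let $\chi$ be a smooth probability density on $SO(d)$, supported in $\{|k|\le\eta\}$, with $\|\chi\|_{C^n}\lesssim_n\eta^{-n-\dim SO(d)}$ for all $n$. Put
$$M:=\int_{SO(d)}R_k\,\chi(k)\,dk.$$
Lemma 4.3 gives $\|T(I-M)\|\lesssim\eta^c$. Since $\|T\|\le1$, we obtain
$$|\langle U,V\rangle|\lesssim\|U\|_2\big(\eta^c\|V\|_2+\|MV\|_2\big).\tag{4.2}$$

It remains to bound $MV$. Every $k\in SO(d)$ fixes $a_0=0$, so
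$$MV(x,g)=f_0(x)\int_{SO(d)}f_1(x+gka_1)\chi(k)\,dk.$$
For fixed $g$, the integral is a Fourier multiplier applied to $f_1$, with symbol
$$m_g(\xi)=\int_{SO(d)}e^{2\pi i\xi\cdot gka_1}\chi(k)\,dk.$$
This is the Fourier transform of a smooth density on the sphere of radius $|a_1|\in[\theta,1]$. Each $C^n$ norm of the density is bounded by a power of $\eta^{-1}$, uniformly in $g$.

By stationary phase [St, Chapter VIII], the Fourier transform of a smooth density on the sphere is $O((1+|\xi|)^{-(d-1)/2})$, with a constant controlled by finitely many derivatives of the density. As $d\ge3$, there is thus $b=b(d)$ with
$$|m_g(\xi)|\lesssim\eta^{-b}(1+|\xi|)^{-1}.$$
Plancherel's theorem in $x$ gives $\|MV\|_2\lesssim\eta^{-b}\|f_0\|_\infty\|f_1\|_{H^{-1}}$. Insert this and (4.1) into (4.2). ∎

*Proof of Theorem D.* Replace $f$ by $f(r\,\cdot)$ and $\delta$ by $\delta/r$. This multiplies both sides of the inequality by $r^{-d}$, so we may assume that $r=1$.

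Put $w:=f-f*\varphi_\delta$. Since $|1-\hat\varphi(\delta\xi)|\lesssim\min\{1,\delta|\xi|\}$, we have
$$\|w\|_2\lesssim\|f\|_2\qquad\text{and}\qquad\|w\|_{H^{-1}}\lesssim\delta\|f\|_2.$$

The difference $\Lambda_a(f)-\Lambda_a(f*\varphi_\delta)$ is a sum of $d+1$ terms. In each term, one entry is $w$ and every other entry is $f$ or $f*\varphi_\delta$. Relabel the vertices so that $w$ is in position $1$; the relabelled simplex is still in $\mathcal S_\theta$. By Proposition 4.4, each term is
$$\lesssim(\eta^c+\eta^{-b}\delta)\,\|f\|_2^2\|f\|_\infty^{d-1}.$$
Choosing $\eta:=\delta^{1/(b+c)}$ proves the theorem with $\sigma:=c/(b+c)$. ∎

## 5. Sets avoiding patterns

### 5.1. The classification

We use the following results of Máthé [Má, §6]. The second is originally due to Falconer and Maga.

**Theorem 5.1** ([Má]).

1. *Let $P$ be a non-zero polynomial of degree $n\ge1$ on $(\mathbb R^d)^k$ with rational coefficients, and let $\Psi_1,\dots,\Psi_k$ be $C^1$ diffeomorphisms of $\mathbb R^d$. There is a compact set in $\mathbb R^d$ of Hausdorff dimension $d/n$ containing no distinct points $x_1,\dots,x_k$ with $P(\Psi_1(x_1),\dots,\Psi_k(x_k))=0$.*
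2. *Every three-point subset of $\mathbb R^2$ is avoidable.*

*Proof of Corollary 1.3.* Suppose that $F$ is affinely dependent. Then there are distinct $y_1,\dots,y_k\in F$ and non-zero reals $t_1,\dots,t_k$ with
$$\sum_it_i=0\qquad\text{and}\qquad\sum_it_iy_i=0.$$
The images of the $y_i$ under any similarity satisfy the same linear relation. Apply Theorem 5.1(1) with $\Psi_i(x)=t_ix$, taking $P$ to be the sum of the first coordinates of its $k$ arguments. This shows that $F$ is avoidable.

Now let $F$ be affinely independent. If $d\ge3$, then $F$ is part of a simplex, and Theorem A shows that $F$ is not avoidable. If $d\le2$, then either $F$ has at most two points and is clearly not avoidable, or Theorem 5.1(2) applies. ∎

### 5.2. Dependence on the shape

The next example is a standard use of Behrend's construction; compare [FSY].

**Proposition 5.2.** *For every $d\ge2$ and $s<d$, there are a simplex $a$ and a compact set $K\subset\mathbb R^d$ with $\dim_{\mathrm H}K>s$ such that $K$ has no subset similar to $a$.*

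*Proof.* By Behrend's theorem [Be], there are sets $D\subset\{0,\dots,N-1\}$ of size $N^{1-o(1)}$ without non-trivial three-term arithmetic progressions. Let
$$K_0:=\Big\{\sum_{j\ge1}x_j(4N)^{-j}:x_j\in D\Big\},\qquad K:=K_0^d.$$
Then $\dim_{\mathrm H}K=d\log|D|/\log(4N)$, which exceeds $s$ for large $N$.

Let $x,y,z\in K_0$ be not all equal, and let $j$ be the first index at which their digits are not all equal. Then $x_j+z_j-2y_j$ is a non-zero integer. Summing the tails gives
$$|x+z-2y|\ge\tfrac12(4N)^{-j}\qquad\text{and}\qquad|x-z|\le N(4N)^{-j}.$$
Applying this in each coordinate, we get $|x+z-2y|\ge|x-z|/(2N)$ for all $x,y,z\in K$. So any simplex with $|a_0+a_2-2a_1|<|a_0-a_2|/(2N)$ has the required property. ∎

## Appendix A. Proof of the smoothing lemma

We need a well-known sublevel set estimate.

**Lemma A.1.** *Let $p$ be a trigonometric polynomial on $\mathbb T^n$, of degree at most $q\geq1$ in each variable, with $\sup|p|\ge1$. Then*
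$$|\{|p|\le\beta\}|\lesssim_{n,q}\beta^{c_0},\qquad\beta\in(0,1],$$
*where $c_0=c_0(n,q)>0$.*

*Proof.* First consider a trigonometric polynomial $p$ in one variable with a coefficient of modulus at least $\tau$. Factor the algebraic polynomial $e^{iqt}p(t)$ in $z=e^{it}$. This gives
$$|p(t)|\gtrsim_q\tau\prod_j\min\{1,|e^{it}-z_j|\},$$
where there are at most $2q$ roots $z_j$. Hence $|\{|p|\le\beta\}|\lesssim_q(\beta/\tau)^{1/2q}$.

In general, regard $p$ as a polynomial in the last variable. One of its coefficients is a trigonometric polynomial in the other variables with supremum $\gtrsim_q1$. By induction, this coefficient has modulus at least $\beta^{1/2}$ outside a set whose measure is bounded by a constant times a power of $\beta$. Apply the one-variable estimate with $\tau=\beta^{1/2}$. ∎

*Proof of Lemma 4.3.* The set $\{a\in\mathcal S_\theta:a_0=0\}$ is compact. It therefore suffices to prove the estimate uniformly for $a$ near a fixed simplex $a^*$. Choose the fields $X_j$ continuously near $a^*$. We now regard elements of $\mathfrak g$ as left-invariant vector fields on $G$.

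*Step 1: a word of full rank.* By a *word* we mean a map
$$\Phi(s)=\exp(s_1X_{j_1})\cdots\exp(s_nX_{j_n}),\qquad s\in\mathbb T^n.$$
For $a=a^*$, choose a word and a point at which the rank of $d\Phi$ is as large as possible. The rank is constant near this point. So $\Phi$ maps a neighbourhood of the point onto a submanifold $\Sigma\subset G$ whose dimension equals that rank.

Every $X_j$ is tangent to $\Sigma$, since otherwise appending $\exp(tX_j)$ would increase the rank. Hence all iterated brackets of the $X_j$ are tangent to $\Sigma$. By Lemma 4.2, $\dim\Sigma=\dim G$.

Since $T^*T=P_m\cdots P_1P_0P_1\cdots P_m$, for each $N\geq 1$ we can write
$$(T^*T)^N=\int_{\mathbb T^n}R_{\Phi(s)}\,ds\tag{A.1}$$
for a word $\Phi$. When $N$ is large, the word of full rank found above is obtained from this $\Phi$ by setting some of the variables to zero. Fix such an $N$, and from now on let $\Phi$ be the word in (A.1).

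Fix a basis of $\mathfrak g$. Let $D(s)$ be the matrix whose columns are the vectors $\Phi(s)^{-1}\partial_i\Phi(s)\in\mathfrak g$, and put
$$\Gamma(s):=\det\big(D(s)D(s)^{\mathsf T}\big)\ge0.$$
The entries of $D$ are trigonometric polynomials of bounded degree, with coefficients depending continuously on $a$. For $a=a^*$, the function $\Gamma$ is not identically zero. Thus $\sup\Gamma\gtrsim1$ for $a$ near $a^*$, and Lemma A.1 gives
$$|\{\Gamma\le2\beta\}|\lesssim\beta^{c_0},\qquad\beta\in(0,1].\tag{A.2}$$
Here and below, the constants may depend on $a^*$ but are uniform for $a$ near $a^*$.

*Step 2: integration by parts.* It suffices to consider $k=\exp(tY)$, where $Y\in\mathfrak{so}(d)$ is a unit vector and $t=|k|\le1$. We claim that every bounded smooth function $F$ on $G$ satisfies
$$\Big|\int_{\mathbb T^n}\big(F(\Phi(s)k)-F(\Phi(s))\big)\,ds\Big|\lesssim t^{c'}\|F\|_\infty,\qquad c':=\frac{c_0}{2+c_0}.\tag{A.3}$$

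On $\{\Gamma>0\}$, define the vector field $Z:=D^{\mathsf T}(DD^{\mathsf T})^{-1}Y$. Then $DZ=Y$, so
$$Z\cdot\nabla(H\circ\Phi)=(YH)\circ\Phi$$
for every smooth function $H$ on $G$.

Fix a smooth $\psi\colon\mathbb R\to[0,1]$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Put $\omega:=\psi(\Gamma/\beta)$. By Cramer's rule, $\Gamma Z$ is a trigonometric polynomial with bounded coefficients. Hence $\omega Z$ is smooth on $\mathbb T^n$, and $|\operatorname{div}(\omega Z)|\lesssim\beta^{-2}$.

Let $F_\tau(h):=F(h\exp(\tau Y))$, so that $\partial_\tau F_\tau=YF_\tau$. Integrating by parts, we get
$$\Big|\frac d{d\tau}\int\omega\,(F_\tau\circ\Phi)\,ds\Big|=\Big|\int\operatorname{div}(\omega Z)\,(F_\tau\circ\Phi)\,ds\Big|\lesssim\beta^{-2}\|F\|_\infty.$$
Integrate over $\tau\in[0,t]$, and use (A.2) on the set where $\omega\ne1$. This bounds the left side of (A.3) by a constant times
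$$(t\beta^{-2}+\beta^{c_0})\|F\|_\infty.$$
The choice $\beta:=t^{1/(2+c_0)}$ proves (A.3).

*Step 3: the operator bound.* Apply (A.3) to $F(h):=\langle R_hW,W'\rangle$, where $W,W'\in C_c^\infty(G)$. This function is smooth and bounded by $\|W\|_2\|W'\|_2$. By (A.1),
$$\|(T^*T)^N(R_k-I)\|\lesssim|k|^{c'}.$$

Finally, let $V\in L^2(G)$ and put $W:=(R_k-I)V$, so that $\|W\|_2\le2\|V\|_2$. The operator $T^*T$ is positive. The spectral theorem and Hölder's inequality therefore give
$$\|TW\|_2^2=\langle T^*TW,W\rangle\le\langle(T^*T)^NW,W\rangle^{1/N}\,\|W\|_2^{2-2/N}\lesssim|k|^{c'/N}\|V\|_2^2.$$
This is the required estimate near $a^*$, with exponent $c'/(2N)$. Taking the smallest exponent over a finite cover by such neighbourhoods completes the proof. ∎
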